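# Minimal surfaces from the Seiberg-Witten functional

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Jost, Peng and Wang [JPW] proposed to study the Seiberg-Witten equations through the functional whose zeros they describe. They proved the Palais-Smale condition, which produces minimizers and minimax solutions of the second order equations, and they left two questions. When does a minimizer solve the first order equations? And what geometry is contained in the other solutions? Later work treats existence and stability of critical points ([D1], [D2]) and the gradient flow [HS], but we know of no geometric description of these solutions.

For the first order equations such a description is due to Taubes ([T3], [T4]). He perturbs them by a large multiple of a self-dual harmonic form $\omega$ which vanishes transversally along a union $Z$ of circles. Monopoles then concentrate on pseudoholomorphic curves with boundary $Z$. Such forms exist for generic metrics on every closed oriented 4-manifold with $b^+>0$, see [Ho].

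The main result of this paper extends this picture to the second order equations. Every sequence of solutions with bounded normalized energy has a subsequence which concentrates on a minimal surface spanning $Z$, in the sense of stationary integral varifolds, for the singular metric $|\omega|g/\sqrt2$. The value of the functional converges to $2\pi$ times the area minus the symplectic area. Minimizers converge to solutions of the Plateau problem for $Z$, and their energy tends to zero exactly when the relevant class contains a pseudoholomorphic current. Moreover, every $Spin^c$-structure carries arbitrarily many irreducible non-minimizing solutions once the perturbation is large. The $k$-th minimax solution gives a minimal surface of area comparable to $\sqrt k$. Nothing is assumed about the Seiberg-Witten invariants.

The closest earlier results concern the abelian Higgs functional on a closed manifold with a smooth metric. Pigati and Stern [PS] proved that its critical points converge to stationary integral varifolds, and Parise, Pigati and Stern [PPS] proved its $\Gamma$-convergence to area. Shibata [Sh] studies its higher minimax values with the help of monopoles. Away from $Z$ we follow the plan of [PS]: a bound for the discrepancy, monotonicity, decay and slicing. Near $Z$ this plan fails, because the Higgs field loses its mass and the curvature enters the Pohozaev identity with the wrong sign. Section 4 contains the argument which excludes a loss of energy there. The boundary $Z$ is not imposed, as it is in the Allen-Cahn approach to the Plateau problem [GL]. It arises from a smooth equation on a closed manifold.

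We do not prove that the varifolds coming from non-minimizing solutions are smooth. To our knowledge this is open in dimension four even for the abelian Higgs functional; for dimension three see [BGH]. Nor do we obtain new invariants of the smooth structure.

## 1. The perturbed Seiberg-Witten equation

Let $(X,g)$ be a closed, connected, oriented Riemannian 4-manifold with scalar curvature $s$. Fix a $Spin^c$-structure with spinor bundles $W^\pm$, and put $c_1=c_1(\det W^+)$. All inner products are real, and $|e^1\wedge e^2|=1$.

A $Spin^c$-connection $A$ has curvature $R^g-iF_A$ on $W^+$. Here $R^g$ comes from the Levi-Civita connection and $F_A$ is a real closed form in the class $\pi c_1$. For a real 1-form $a$ we write $\nabla_{A+a}=\nabla_A-ia$. Define $\sigma(\psi)\in\Lambda^+$ by
$$4\langle\sigma(\psi),\eta\rangle=\langle i\eta\cdot\psi,\psi\rangle\qquad(\eta\in\Lambda^+).$$

Let $\omega$ be a self-dual harmonic form, transverse to the zero section of $\Lambda^+$. Its zero set $Z$ may be empty. Put
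$$f=|\omega|/\sqrt2,\qquad X'=X\setminus Z,\qquad \tilde g=fg,\qquad N_\delta=\{f<\delta\}.$$
Then $(X',\tilde g,\omega)$ is almost Kähler, with almost complex structure $J$. Norms, balls and integrals refer to $g$, while areas and masses $\mathbf M$ refer to $\tilde g$. The constants $c,C>0$ are independent of $\varepsilon\in(0,1]$.

**Definition 1.1.** The perturbed Seiberg-Witten equations are
$$D_A\psi=0,\qquad \varepsilon^2F_A^++\sigma(\psi)=\tfrac14\omega .$$

Up to normalization these are the equations of [T4], with parameter $r=\varepsilon^{-2}$.

**Definition 1.2.** The normalized Seiberg-Witten functional is
$$SW_\varepsilon(A,\psi)=\int_X|D_A\psi|^2+2\varepsilon^{-2}\big|\varepsilon^2F_A^++\sigma(\psi)-\tfrac14\omega\big|^2 .$$

For $\omega=0$ it becomes a multiple of the functional of [JPW] after rescaling $\psi$.

On $X'$ the endomorphism $i\omega\cdot$ of $W^+$ has eigenvalues $\pm2f$. Let $E$ be the positive eigenline, and write $\psi=\alpha+\beta$ with $\alpha\in E$ and $\beta\perp E$. Put
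$$w=\tfrac12(f-|\psi|^2),\qquad U=2|\sigma(\psi)-\tfrac14\omega|^2=w^2+f|\beta|^2,$$
$$e=|\nabla_A\psi|^2+\varepsilon^2|F_A|^2+\varepsilon^{-2}U .$$
The Weitzenböck formula $D_A^*D_A=\nabla_A^*\nabla_A+\frac s4-iF_A^+\cdot$ gives
$$SW_\varepsilon=\mathcal E_\varepsilon-\pi c_1\cdot[\omega]+\pi^2\varepsilon^2c_1^2,\qquad \mathcal E_\varepsilon=\int_X e+\tfrac s4|\psi|^2. \tag{1.1}$$
The Euler-Lagrange equations are therefore
$$\nabla_A^*\nabla_A\psi+\tfrac s4\psi=\varepsilon^{-2}(w\psi-f\beta),\qquad \varepsilon^2d^*F_A=j:=\langle\nabla_A\psi,i\psi\rangle . \tag{1.2}$$
Their coefficients are smooth on all of $X$, since $w\psi-f\beta=\frac14i\omega\cdot\psi-\frac12|\psi|^2\psi$.

**Lemma 1.3.** *Every pair satisfies $\int e\le2SW_\varepsilon+C$. Every smooth solution of (1.2) satisfies $|\psi|\le C$.*

*Proof.* The first claim follows from $\frac s4|\psi|^2\ge-C-\frac12U$. For the second, apply the maximum principle to
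$$\tfrac12\Delta|\psi|^2=|\nabla_A\psi|^2+\tfrac s4|\psi|^2-\varepsilon^{-2}(w|\psi|^2-f|\beta|^2), \tag{1.3}$$
where $\Delta=-d^*d$. ∎

We need coordinates near $Z$. Choose there a unit section $\nu$ of $W^+$, and an orthonormal frame of $\Lambda^+$ whose first member is a positive multiple of $\sigma(\nu)$. Let $t\in Z$ be the nearest point, and let $x\in\mathbb R^3$ be the components of $\omega/\sqrt2$. By transversality $(t,x)$ are coordinates, and $f=|x|$. The $E$-component of $\nu$ satisfies
$$|\nu_E|^2=\tfrac12(1+x_1/|x|). \tag{1.4}$$
It vanishes transversally on the collar $\{x_1<0,\ x_2=x_3=0\}$, which has boundary $Z$.

On a ball in $X'$, choose a section $\psi_0$ of $E$ with $|\psi_0|^2=f$. Let $A_0$ be the unique connection with $\langle\nabla_{A_0}\psi_0,i\psi_0\rangle=0$. This *vacuum* is unique up to gauge. Hence $F_0=F_{A_0}$ and $e_0=|\nabla_{A_0}\psi_0|^2$ are defined on all of $X'$.

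The $k$-th derivatives of the projection to $E$ are $O(f^{-k})$, so $e_0\le C/f$ and $|F_0|\le C/f^2$. Thus
$$b=\int_Xe_0+\tfrac s4f$$
is finite. The connection induced on $E$ by any $A$ has real curvature $F_A-F_0$.

**Definition 1.4.** $\mathcal Z$ is the set of integer rectifiable 2-currents in $X'$ which have finite mass, have no boundary in $X'$, and represent $c_1(E)\in H^2(X';\mathbb Z)\cong H_2(X,Z;\mathbb Z)$.

By (1.4), the boundary of this class is $Z$, suitably oriented.

**Lemma 1.5.** *For every $\Gamma\in\mathcal Z$ we have $\pi c_1\cdot[\omega]=b+2\pi\Gamma(\omega)$.*

*Proof.* The Clifford relations give, for every pair and every vector $Y$,
$$\langle D_A\psi,iY\cdot\psi\rangle=(j+2d^*\sigma(\psi))(Y).$$
For the vacuum the right side vanishes, and the vectors $iY\cdot\psi_0$ fill $W^-$. So $D_{A_0}\psi_0=0$, and the Weitzenböck formula gives $\langle F_0,\omega\rangle=e_0+\frac s4f-\frac12\Delta f$. Hence $\int F_0\wedge\omega=b$.

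Near $Z$ we have $\omega=d\lambda$ with $|\lambda|\le Cf^2$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\omega_\delta=\omega-d(\chi(f/\delta)\lambda)$. This form is closed, has compact support in $X'$, and satisfies $|\omega_\delta|\le Cf$. For any smooth $A$,
$$\pi c_1\cdot[\omega]=\int F_A\wedge\omega_\delta=\int F_0\wedge\omega_\delta+2\pi\Gamma(\omega_\delta).$$
Let $\delta\to0$ and use dominated convergence. ∎

So the symplectic area $\Gamma(\omega)$ is the same for all $\Gamma\in\mathcal Z$. By Wirtinger's inequality $\Gamma(\omega)\le\mathbf M(\Gamma)$, with equality exactly when $\Gamma$ is $J$-holomorphic.

Finally, an *integral varifold* $V$ in $(X',\tilde g)$ is a countably 2-rectifiable set with a positive integer multiplicity. Its area measure is written $\|V\|$. It is *stationary* if $\int\operatorname{div}^{\tilde g}_{\Pi}Y\,d\|V\|=0$ for all vector fields $Y$ with compact support in $X'$, where $\Pi$ is the tangent plane.

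## 2. The set-up

Fix a smooth connection $A_1$ and let
$$\mathcal C=\{(A_1+a,\psi):\ a,\psi\in L^{1,2},\ d^*a=0\}.$$
Every pair of class $L^{1,2}$ is carried into $\mathcal C$ by a gauge transformation $e^{i\theta}$, where $\theta$ has mean zero and depends continuously on $a$. We give $\mathcal C$ the complete metric $\|\dot a\|_{L^{1,2}}^2+\|\dot\psi\|_{L^2}^2+\|\nabla_A\dot\psi\|^2_{L^2}$. It is invariant under the remaining gauge transformations, among them the constants $S^1$.

**Lemma 2.1.** *For fixed $\varepsilon$, the functional $SW_\varepsilon$ satisfies the Palais-Smale condition on $\mathcal C$ modulo gauge. Its critical points are smooth solutions of (1.2).*

*Proof.* We use the test section of [JPW]. As in [JPW, Lemma 2.5], a Palais-Smale sequence $(A_1+a_n,\psi_n)$ is bounded in $L^{1,2}$ after a change of gauge. Pass to a weak limit $(A_1+a,\psi)$.

For a large constant $M$, testing with $(1-M/|\psi_n|)^+\psi_n$ gives
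$$\int_{\{|\psi_n|>2M\}}|\nabla_{A_n}\psi_n|^2+|\psi_n|^4\to0 .$$
Hence $\psi_n\to\psi$ in $L^4$. Also $j_n$ is the sum of a bounded sequence in $L^2$ and a null sequence in $L^{4/3}$. Since $a_n-a$ tends to zero in $L^2$ and is bounded in $L^4$, testing with it gives $a_n\to a$ in $L^{1,2}$. Testing with $\psi_n-\psi$ then gives $\psi_n\to\psi$ in $L^{1,2}$.

By gauge invariance, a critical point in $\mathcal C$ solves (1.2) weakly. The first test gives $|\psi|\le M$, and smoothness follows by the bootstrap of [JPW, Theorem 3.1]. ∎

For $k\ge0$ define
$$\ell_k(\varepsilon)=\inf_\gamma\ \max_{S^{2k+1}}SW_\varepsilon\circ\gamma ,$$
where $\gamma:S^{2k+1}\to\mathcal C$ runs over the continuous $S^1$-equivariant maps. By Lemma 2.1 and the equivariant deformation lemma, each $\ell_k(\varepsilon)$ is a critical value. The first one, $\ell_0(\varepsilon)$, is the minimum.

To estimate these values we use the abelian Higgs energy
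$$AH_\varepsilon(u,\nabla)=\int|\nabla u|^2+\varepsilon^2|F_\nabla|^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}$$
of a section and a connection of a Hermitian line bundle. For $|u|\le1$ its integrand bounds the norm of the Jacobian
$$\mathcal J=F_\nabla+d\langle\nabla u,iu\rangle=(1-|u|^2)F_\nabla+2\langle i\nabla_\cdot u,\nabla_\cdot u\rangle . \tag{2.1}$$
Given $(A,\psi)$, put $u=\alpha/\sqrt f$. On compact subsets of $X'$,
$$\sqrt f\,|\nabla u|\le|\nabla_A\psi|+C|\psi|,\qquad F_\nabla=F_A-F_0,\qquad \tfrac14f^2(1-|u|^2)^2\le U. \tag{2.2}$$
So $e$ bounds the abelian Higgs energy of $u$ for the metric $\tilde g$, up to terms of lower order. The same holds for the truncation $\hat u=u/\max(1,|u|)$.

**Lemma 2.2.** *For every $\Gamma\in\mathcal Z$,*
$$\limsup_{\varepsilon\to0}\ell_0(\varepsilon)\le2\pi\big(\mathbf M(\Gamma)-\Gamma(\omega)\big).$$

*Proof.* Step 1 (vortices along a surface). Let $\zeta$ be a transverse section of $E$ which equals $f^{3/2}\nu_E$ near $Z$. Its zero set $\Sigma$ belongs to $\mathcal Z$.

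The radial vortex on $\mathbb C$ has section $h(|z|)z/|z|$ and connection form $p(|z|)\,d\arg z$. It is smooth, has $AH_1=2\pi$ and $0\le h,p\le1$, and $1-h,\ 1-p,\ h',\ p'$ decay exponentially ([T1], [JT]). Using the connection induced by $A_1$, put
$$\Theta=|\zeta|^{-2}\langle\nabla\zeta,i\zeta\rangle,\qquad \psi_\varepsilon=\sqrt f\,h(|\zeta|/\varepsilon)\frac{\zeta}{|\zeta|},\qquad A_\varepsilon=A_1+p(|\zeta|/\varepsilon)\Theta .$$
This pair is Lipschitz on $X$, and $F_{A_\varepsilon}=(1-p)F_{A_1}+pF_0+dp\wedge\Theta$.

Near $Z$ we have $|\nabla\zeta|\le Cf^{1/2}$ and $p^2\le p\le Cf^3/\varepsilon^2$. It follows that
$$e\le Cf^{-1}+C\varepsilon^{-2}f^2\exp(-cf^{3/2}|\nu_E|/\varepsilon).$$
By (1.4), the integral of the right side over $\{f=\rho\}$ is at most $C\rho$. So the energy in $N_\delta$ is at most $C\delta^2$, uniformly in $\varepsilon$.

Outside $N_\delta$ the pair tends exponentially to the vacuum away from $\Sigma$. Rescaling the normal coordinates of $\Sigma$ by $\varepsilon$, we obtain
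$$\lim_{\varepsilon\to0}\mathcal E_\varepsilon(A_\varepsilon,\psi_\varepsilon)=b+\int_\Sigma\mathcal G\;d\mathrm{area}. \tag{2.3}$$
Here $\mathcal G$ is the planar energy of the pull-back of the radial vortex by the linear map $\nabla\zeta:(N\Sigma,\tilde g)\to E$. This map and its inverse are bounded along $\Sigma$.

Keeping $\Sigma$ fixed, we can make $\nabla\zeta$ an isometry outside any given $N_\delta$, interpolating through maps with uniform bounds. Then $\mathcal G=2\pi$ outside $N_\delta$. So (2.3) comes arbitrarily close to $b+2\pi\mathbf M(\Sigma)$.

Step 2 (choice of the surface). By (1.1) and Lemma 1.5, it remains to find such a $\Sigma$ with area at most $\mathbf M(\Gamma)$ plus an arbitrarily small error. Fix one section $\zeta_0$ as above, with zero set $\Sigma_0$.

Let $L(\delta)$ be the $g$-length of the slice of $\Gamma$ by $\{f=\delta\}$. Since $\int\delta L(\delta)\,d\delta<\infty$, we can choose $\delta$ and $\delta^2L(\delta)$ small. The currents $\Gamma$ and $\Sigma_0$ have the same class. So there is an integral current $Q$ in $\partial N_\delta$ such that $(\Gamma-\Sigma_0)|_{X\setminus N_\delta}+Q$ bounds in $X\setminus N_\delta$.

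For $\delta'\ll\delta$, replace the part of $\Gamma$ in $N_\delta$ by three pieces:

- the radial cylinder over the slice, between the levels $\delta$ and $\delta'$;
- the radial image of $Q$ in $\partial N_{\delta'}$;
- the collar $\Sigma_0\cap N_{\delta'}$.

The first has mass at most $C\delta^2L(\delta)$. The masses of the others tend to zero with $\delta'$. The new cycle equals $\Sigma_0$ near $Z$ and differs from $\Sigma_0$ by the boundary of a compactly supported current.

We now smooth it away from $Z$. Approximate it in mass by a Lipschitz chain [F, 4.2.20] and glue the triangles in pairs to a surface. Perturb to an immersion with transverse double points, and replace these by small annuli. The area increases arbitrarily little. The resulting embedded surface is dual to the Euler class of $E$ relative to $\zeta_0$, so it is the zero set of a section as in Step 1. ∎

The next proof adapts the method of Gromov and Guth for spaces of cycles [Gu]. Families coming from $\mathbb{CP}^2$, and products of configurations, are also used in [Sh].

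**Lemma 2.3.** *There are $c,C>0$, independent of $k\ge1$, such that for all $\varepsilon\le\varepsilon(k)$*
$$c\sqrt k-C\le\ell_k(\varepsilon)\le C\sqrt k .$$

*Proof.* Step 1 (upper bound). Choose $m\le C\sqrt k$ with $m(m+3)/2\ge k$. By Bradlow's theorem [Br], for small $\varepsilon$ each nonzero $P\in H^0(\mathbb{CP}^2,\mathcal O(m))$ is carried to a solution of the vortex equations by a unique positive complex gauge transformation. That solution has $|u|\le1$ and $AH_\varepsilon\le Cm$. It depends continuously and $S^1$-equivariantly on $P$.

Take a map $X\to\mathbb C^2\subset\mathbb{CP}^2$ which is affine and injective on each simplex of a fixed triangulation. Pulling back multiplies energies by at most a fixed constant. This remains true for our compact family after a sufficiently fine mollification of the map. We get an equivariant $S^{2k+1}$-family of pairs $(v,d-ia)$ on $X\times\mathbb C$, with $|v|\le1$ and $AH_\varepsilon\le Cm$.

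Let $(A_\varepsilon,\sqrt f\,u_\varepsilon)$ be the pair built from $\zeta_0$ in Lemma 2.2. Since
$$0\le1-|vu_\varepsilon|^2\le(1-|v|^2)+(1-|u_\varepsilon|^2),$$
the products $(A_\varepsilon+a,\sqrt f\,vu_\varepsilon)$ have $SW_\varepsilon\le Cm$.

Step 2 (lower bound). In a fixed compact coordinate ball of $X'$, take $k$ disjoint coordinate balls $B$ of radius $R=\rho_0k^{-1/4}$, with $\rho_0$ small. On $B$, trivialize $E$ by $\psi_0/\sqrt f$. Write $A-A_0=d\theta+a'$, where $\theta$ has mean zero and $a'$ is $L^2(B)$-orthogonal to all exact forms. Then
$$I_B(A,\psi)=\int_Be^{-i\theta}\hat u$$
is continuous and equivariant on $\mathcal C$.

Suppose that $\varepsilon\le R$ and $\int_Be\le\tau R^2$. Rescale $B$ to unit size. By (2.2) the abelian Higgs energy of $\hat u$ is at most $C(\tau+\rho_0^2)$. By (2.1), $da'$ is the sum of a form small in $L^1$ and the differential of a form small in $L^2$. So $a'$ is small in $L^1$, by the elliptic estimate for the Hodge decomposition on a ball.

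Thus $d(e^{-i\theta}\hat u)$ is small in $L^1$, while $|\hat u|$ is close to $1$ in $L^2$. For small $\tau$ and $\rho_0$, the Poincaré inequality gives $I_B\ne0$.

By the Borsuk-Ulam theorem, the image of every $\gamma$ contains a pair at which all $k$ functions $I_B$ vanish. This pair has $\int e\ge k\tau R^2=c\sqrt k$. Now apply Lemma 1.3. ∎

## 3. Estimates for solutions

In this section and the next, $(A,\psi)$ solves (1.2) with $SW_\varepsilon(A,\psi)\le\Lambda$, and constants may depend on $\Lambda$. We drop the subscript $A$ and put
$$\xi=\varepsilon^2|F|-w,\qquad m(y,R)=R^{-2}\int_{B_R(y)}e .$$

**Theorem 3.1.** *For each compact $K\subset X'$ there are $c,C,R_0>0$ such that, for small $\varepsilon$, there is a compact set $S_\varepsilon\subset X'$ with the following properties.*

1. *$\xi\le C\varepsilon$ and $e\le C\varepsilon^{-2}$ on $K$.*
2. *For $y\in K$, the function $m(y,R)+CR$ is nondecreasing and at most $C$ on $(0,R_0]$.*
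3. *For $y\in S_\varepsilon$ we have $\varepsilon^2e(y)\ge c$, and $m(y,R)\ge c$ for $\varepsilon\le R\le R_0$.*
4. *On $K\setminus S_\varepsilon$ we have $\alpha\ne0$. Taking $\psi_0=\sqrt f\,\alpha/|\alpha|$ and $\varrho=\operatorname{dist}(\cdot,S_\varepsilon)$,*
$$\varepsilon^{-1}|\psi-\psi_0|+|\nabla\psi-\nabla_{A_0}\psi_0|+\varepsilon|F|\le C\varepsilon^{-1}e^{-c\varrho/\varepsilon}+C\varepsilon .$$

We begin with two lemmas which hold on all of $X$. Put
$$G=\varepsilon^2|F|+\tfrac12|\psi|^2=\xi+\tfrac12f .$$

**Lemma 3.2.** *We have $\xi\le C\varepsilon^{1/3}$, and in the weak sense*
$$\Delta G\ge\varepsilon^{-2}|\psi|^2\xi-CG, \tag{3.1}$$
$$\Delta\xi^+\ge\varepsilon^{-2}|\psi|^2\xi^+-C/f. \tag{3.2}$$

*Proof.* Differentiating the second equation of (1.2) gives
$$\varepsilon^2dd^*F=2\langle i\nabla_\cdot\psi,\nabla_\cdot\psi\rangle-|\psi|^2F+\langle R^g\psi,i\psi\rangle .$$
The first form on the right has norm at most $|\nabla\psi|^2$. By the Bochner formula and Kato's inequality,
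$$\Delta(\varepsilon^2|F|)\ge|\psi|^2|F|-|\nabla\psi|^2-CG .$$
Adding (1.3) gives (3.1). Since $|\Delta f|\le C/f$, we get (3.2) with an additional term $-C\xi^+$.

Now $\|\xi\|_{L^2}\le C\varepsilon$, and $\|1/f\|_{L^{5/2}(B_R)}\le CR^{3/5}$. The local bound for subsolutions gives $\xi^+\le C(\varepsilon R^{-2}+R)$. Take $R=\varepsilon^{1/3}$. This also absorbs the additional term. ∎

In particular $|\psi|$ and $\varepsilon^2|F|$ are bounded. So on balls of bounded radius for the metric $\varepsilon^{-2}g$, in a Coulomb gauge, the solution is uniformly bounded in every $C^k$.

The stress tensor is
$$T(Y,Y')=e\,g(Y,Y')-2\langle\nabla_Y\psi,\nabla_{Y'}\psi\rangle-2\varepsilon^2\langle\iota_YF,\iota_{Y'}F\rangle .$$
It satisfies $T\le eg$. Since $\varepsilon^4|F|^2-w^2\le2\varepsilon\xi^+\sqrt e$, we also have
$$\operatorname{tr}T=2|\nabla\psi|^2+4\varepsilon^{-2}U\ge2e-4\varepsilon^{-1}\xi^+\sqrt e . \tag{3.3}$$

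**Lemma 3.3.** *For every smooth vector field $Y$ which vanishes on $Z$,*
$$\int_X\Big\langle T,\nabla Y+\frac{Yf}{2f}\,g\Big\rangle=\int_X\mathcal R,\qquad|\mathcal R|\le C\Big(\frac{|\nabla Y|}f+\frac{|Y|}{f^2}\Big)(1+\sqrt e). \tag{3.4}$$
*Here $\mathcal R$ is linear in $(Y,\nabla Y)$. It is a sum of gauge invariant terms bilinear in $(\psi,\nabla\psi)$ or in $(\psi,\psi)$, with coefficients which are smooth on $X'$ and independent of $\varepsilon$.*

*Proof.* By (1.2) and $dF=0$,
$$(\operatorname{div}T)(Y)=\varepsilon^{-2}U_Y+2\sum_l\langle\nabla_l\psi,R^g(Y,e_l)\psi\rangle-\tfrac s2\langle\psi,\nabla_Y\psi\rangle,$$
where $U_Y=-\langle\sigma(\psi)-\frac14\omega,\nabla_Y\omega\rangle$.

On $X'$ let $B=\frac{Yf}{2f}+B'$, where $B'\in\mathfrak{su}(W^+)$ induces on $\Lambda^+$ the infinitesimal rotation $|\omega|^{-2}\,\omega\times\nabla_Y\omega$. The variation $\dot\psi=B\psi$ changes $\sigma(\psi)$ by an infinitesimal dilation and rotation, and the same linear map sends $\omega$ to $\nabla_Y\omega$. Therefore
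$$\partial_\psi U(B\psi)+U_Y=2\frac{Yf}fU .$$

We have $|B|\le C|Y|/f$ and $|\nabla B|\le C(|\nabla Y|/f+|Y|/f^2)$. Since $1/f\in L^2$, the section $B\psi$ lies in $L^{1,2}$. Testing (1.2) with it gives
$$-\int\varepsilon^{-2}\partial_\psi U(B\psi)=\int\frac{Yf}f\Big(|\nabla\psi|^2+\frac s4|\psi|^2\Big)+2\langle\nabla\psi,(\nabla B)\psi\rangle .$$
Combine the three identities and integrate by parts. ∎

*Proof of Theorem 3.1.* We work on a compact neighbourhood of $K$ in $X'$, which we shrink finitely many times.

Step 1 (monotonicity). In (3.4), let $Y$ approximate the radial field on $B_R(y)$, cut off at the boundary. Use (3.3), $T\le eg$ and $1+\sqrt e\le Re+C/R$. This gives
$$\partial_Rm\ge-C(1+m)-C\varepsilon^{-1}R^{-2}\|\xi^+\|_{L^2(B_R)}\sqrt m . \tag{3.5}$$
We also have the pointwise inequality
$$f\xi^+=|\psi|^2\xi^++2w\xi^+\le|\psi|^2\xi^++3\varepsilon^2e, \tag{3.6}$$
and by (3.2) the mean value inequality
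$$\xi^+(y)\le CR^{-4}\int_{B_R(y)}\xi^++CR^2. \tag{3.7}$$

Integrating (3.2) over $X$ and using (3.6), we get $\int f\xi^+\le C\varepsilon^2$. Then (3.7) with $R=\varepsilon^{1/3}$ gives $\xi^+\le C\varepsilon^{2/3}$. Hence
$$\varepsilon^{-1}R^{-2}\|\xi^+\|_{L^2(B_R)}\le C\min(\varepsilon^{-1/3},\varepsilon^{1/3}R^{-2}).$$
The right side has bounded integral over $R>0$. So (3.5), read as an inequality for $\sqrt{1+m}$, gives $m\le C$.

Now test (3.2) with a cutoff function on $B_{2R}$. With (3.6) this gives $\int_{B_R}\xi^+\le C\varepsilon^2R^2$. Then (3.7) with $R=\sqrt\varepsilon$ gives $\xi^+\le C\varepsilon$, and (3.5) becomes $\partial_Rm\ge-C$. Together with the $C^k$ bounds this proves (1) and (2).

Let $S_\varepsilon$ be the set of points of our neighbourhood where $\varepsilon^2e\ge\tau^2$. The small constant $\tau$ is chosen below. The $C^k$ bounds give $m(y,\varepsilon)\ge c$ on $S_\varepsilon$, and (3) follows by monotonicity.

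Step 2 (decay). Off $S_\varepsilon$ we have $U\le\tau^2$, so $\alpha\ne0$. With $\psi_0$ as in (4), write $\psi=\psi_0+\eta$ and $A=A_0+a$. Then $\langle\eta,i\psi_0\rangle=0$. In the metric $\varepsilon^{-2}g$ put
$$q=|\eta|+|\nabla_{A_0}\eta|+|a|+|da| .$$
The component of $\nabla\psi$ along $i\psi_0$ controls $a$, and so $q\le C(\tau+\varepsilon)$.

In this metric $|\nabla_{A_0}\psi_0|\le C\varepsilon$, and the vacuum solves (1.2) up to $O(\varepsilon^2)$. The component of the first equation along $i\psi_0$ is an equation for $d^*a$. Altogether we find
$$|\nabla_{A_0}^*\nabla_{A_0}\eta+f\eta|+|d^*da+fa|+|d^*a|\le C(q^2+\varepsilon q+\varepsilon^2). \tag{3.8}$$

We claim that there are $L$ and $C$ such that, for small $\tau$ and $\varepsilon$,
$$q(y)\le\tfrac12\sup_{B_{L\varepsilon}(y)}q+C\varepsilon^2$$
whenever this ball misses $S_\varepsilon$.

If not, take counterexamples with $L,C\to\infty$ and $\tau,L\varepsilon\to0$, and divide $(\eta,a)$ by the supremum of $q$. By (3.8) and $L^p$ estimates, the normalized $\eta$, $\nabla_{A_0}\eta$, $a$ and $da$ subconverge locally uniformly. The limit is a bounded nonzero solution of $\Delta v=f_\infty v$ on $\mathbb R^4$, with a constant $f_\infty>0$. There is no such solution.

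Iterating the claim gives $q\le Ce^{-c\varrho/\varepsilon}+C\varepsilon^2$, which is (4). ∎

## 4. Solutions near the zero set

**Theorem 4.1.** *For every sequence of solutions with $\varepsilon\to0$ and $SW_\varepsilon\le\Lambda$,*
$$\lim_{\delta\to0}\ \limsup_{\varepsilon\to0}\int_{N_\delta}e=0 .$$

Dilation normal to $Z$ gives the potential the weight $5$ and the curvature the weight $-1$. So we must bound the curvature energy by the potential energy with a constant less than $5$. Lemma 3.2 gives no such pointwise comparison where $f\lesssim\varepsilon^{1/3}$. We prove an integral one, by an argument resembling the classical bound for the torsional rigidity of a domain by its moment of inertia.

The function $\kappa=\Delta(f^2)$ is smooth and equals $|\nabla\omega|^2>0$ on $Z$. By Kato's inequality, near $Z$,
$$|\nabla f^2|^2\le2f^2|\nabla\omega|^2\le(2+Cf)\,\kappa f^2. \tag{4.1}$$

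**Lemma 4.2.** *For small fixed $\delta$ and $\varepsilon\to0$,*
$$\int_{N_\delta}\kappa\,\varepsilon^2|F|^2\le4\int_{N_\delta}\kappa\,\varepsilon^{-2}U+C\delta^2+o(1).$$

*Proof.* Test (3.2) with $\chi(f/\delta)$. Since $\xi^+\to0$ uniformly,
$$\varepsilon^{-2}\int_{N_\delta}|\psi|^2\xi^+\le C\delta^2+o(1). \tag{4.2}$$
Put
$$\vartheta=\tfrac{11}{20},\qquad H=(G^2-\vartheta^2f^2)^+,\qquad\Omega=\{H>0\}=\{\xi>f/20\}.$$
By Lemma 3.2, both $f$ and $G$ are $O(\varepsilon^{1/3})$ on $\Omega$. In particular $\Omega\subset N_\delta$.

Test (3.1) with $2GH$. As $\xi>0$ on $\Omega$, we get $\int\langle\nabla G^2,\nabla H\rangle\le C\int G^2H$. Hence
$$\int|\nabla H|^2\le(\vartheta^2+o(1))\int\kappa H .$$
On the other hand,
$$\int\kappa H=-\int\langle\nabla f^2,\nabla H\rangle\le\|\nabla H\|_{L^2}\|\nabla f^2\|_{L^2(\Omega)} .$$
With (4.1) these give $\int\kappa H\le(2\vartheta^2+o(1))\int_\Omega\kappa f^2$. Since $3\vartheta^2<1$, for small $\varepsilon$ we obtain
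$$\int_\Omega\kappa\,\varepsilon^4|F|^2\le\int_\Omega\kappa G^2\le\int_\Omega\kappa f^2 .$$
On $\Omega$ we have $f^2\le4w^2+2f|\psi|^2\le4w^2+40|\psi|^2\xi$.

Outside $\Omega$ we have $\xi\le f/20=\frac1{10}(w+\frac12|\psi|^2)$. Multiplying by $\xi^+$ gives $(\xi^+)^2\le\frac1{100}w^2+\frac1{10}|\psi|^2\xi^+$. So there
$$\varepsilon^4|F|^2\le2w^2+2(\xi^+)^2\le4w^2+|\psi|^2\xi^+ .$$
Add the two regions, and use $w^2\le U$ and (4.2). ∎

*Proof of Theorem 4.1.* Use (3.4) with $Y=\chi(f/\delta)\,\kappa\,x\cdot\partial_x$. Then $|Y|\le Cf$ and $|\nabla Y|\le C$, uniformly in $\delta$. Hence
$$\int|\mathcal R|\le C\|1/f\|_{L^2(N_{2\delta})}\le C\delta^{1/2}.$$

On $N_\delta$ we have $Yf=\kappa f$ and $\nabla Y=\kappa(g-v\otimes v)+O(f)$, where $v$ is a unit vector in the direction of $Z$. There the integrand on the left of (3.4) is, up to $O(fe)$,
$$\kappa\big(\tfrac32\operatorname{tr}T-T(v,v)\big)\ge\kappa\big(2|\nabla\psi|^2+5\varepsilon^{-2}U-\varepsilon^2|F|^2\big).$$
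By Lemma 4.2 this controls the integral of $|\nabla\psi|^2+\varepsilon^{-2}U$, and by the same lemma that of $e$. We obtain
$$\int_{N_\delta}e\le C\int_{N_{2\delta}\setminus N_\delta}e+C\delta^{1/2}+o(1).$$

Let $\bar\mu$ be any weak limit of the measures $e\,dvol$ on $X$. It is finite, so $\bar\mu\{\delta\le f\le2\delta\}\to0$ as $\delta\to0$. Therefore $\bar\mu(Z)=0$, which is the assertion. ∎

## 5. The compactness theorem

**Main Theorem.** *Let $X$, $g$, $\omega$ and the $Spin^c$-structure be as in section 1.*

**(a)** *Let $\varepsilon_n\to0$, and let $(A_n,\psi_n)$ be critical points of $SW_{\varepsilon_n}$ with $SW_{\varepsilon_n}(A_n,\psi_n)\le\Lambda$. Then there are a subsequence, a stationary integral varifold $V$ of finite mass in $(X',\tilde g)$, and a current $\Gamma\in\mathcal Z$ with $\|\Gamma\|\le\|V\|$, such that:*

1. *$e_n\,dvol\to2\pi\|V\|+e_0\,dvol$ as measures on all of $X$;*
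2. *$F_{A_n}\to F_0+2\pi\Gamma$ as currents in $X'$;*
3. *the zero sets of $\alpha_n$ converge locally in $X'$ to the support of $V$;*
4. *$SW_{\varepsilon_n}(A_n,\psi_n)\to2\pi\big(\mathbf M(V)-\Gamma(\omega)\big)$.*

**(b)** *If the $(A_n,\psi_n)$ are minimizers, then $\|V\|=\|\Gamma\|$, and $\Gamma$ has least area in $\mathcal Z$. In $X'$ it is a branched minimal surface with multiplicities. Moreover*
$$\lim_{\varepsilon\to0}\min SW_\varepsilon=2\pi\min_{\Gamma\in\mathcal Z}\big(\mathbf M(\Gamma)-\Gamma(\omega)\big).$$
*This limit is zero if and only if $\mathcal Z$ contains a $J$-holomorphic current.*

**(c)** *For every sufficiently large $k$ and all $\varepsilon\le\varepsilon(k)$, there are smooth irreducible solutions of (1.2) at the level $\ell_k(\varepsilon)$, and they are not minimizers. As $\varepsilon\to0$ they subconverge as in (a) to stationary integral varifolds $V_k$ with*
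$$c\sqrt k\le\mathbf M(V_k)\le C\sqrt k .$$
*In particular, the number of gauge classes of irreducible non-minimizing solutions tends to infinity as $\varepsilon\to0$.*

The vacuum is not parallel, so the limit energy has a diffuse part. We first separate it from the concentrated part.

**Proof of Main Theorem.**

Step 1. The limit measure.

Pass to a subsequence along which the measures $e_n\,dvol$ and $T_n\,dvol$ converge. For an exhaustion of $X'$ by compact sets, let also the sets $S_{\varepsilon_n}$ of Theorem 3.1 converge.

By Theorem 3.1(2),(3), at each limit point of these sets the limit of $e_n\,dvol$ has a 2-dimensional density, locally bounded above and away from zero. Away from these points, $e_n\to e_0$ locally uniformly by Theorem 3.1(4). So in $X'$
$$e_n\,dvol\to\mu+e_0\,dvol,\qquad T_n\,dvol\to P\mu+T_0\,dvol .$$
Here $P$ is a bounded field of symmetric tensors and $T_0$ is smooth. The support $S$ of $\mu$ is the local limit of the $S_{\varepsilon_n}$ and has volume zero.

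By Preiss' theorem [Pr], a Radon measure whose 2-dimensional density exists and is positive and finite almost everywhere is rectifiable. This applies to $\mu$.

Step 2. $\mu$ is stationary for $\tilde g$.

Let $Y$ have compact support in $X'$. The terms $\mathcal R_n$ of (3.4) are bounded in $L^2$, and off $S$ they converge to their value on the vacuum. Hence they converge in $L^1$. Integrating the smooth terms by parts, we find a smooth vector field $H_0$ on $X'$ with
$$\int\Big\langle P,\nabla Y+\frac{Yf}{2f}g\Big\rangle d\mu=\int\langle H_0,Y\rangle\,dvol .$$
The left side vanishes when $Y$ is supported off $S$. Since $X'\setminus S$ is dense, $H_0=0$.

We have $P\le g$. Also $\operatorname{tr}P\ge2$ by (3.3), because $\varepsilon^{-1}\xi^+\sqrt e$ is locally bounded in $L^2$.

Blow up the last identity at a Lebesgue point of $P$ where $\mu$ has a tangent plane $\Pi$. This gives $\int_\Pi\langle P,\nabla Y\rangle=0$ for all test fields on $\mathbb R^4$, so $P$ vanishes on $\Pi^\perp$. The two inequalities then force $P$ to be the orthogonal projection to $\Pi$.

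The integrand is now $\operatorname{div}^g_\Pi Y+Yf/f=\operatorname{div}_\Pi^{\tilde g}Y$. So the rectifiable varifold $V$ with $2\pi\|V\|=\mu$ is stationary.

Step 3. $V$ is integral.

Fix a point $y_0$ as in Step 2, and let $\theta>0$ be the density of $\mu$ there with respect to $g$-area. We must show that $\theta\in2\pi f(y_0)\mathbb Z$.

Use normal coordinates $(y,z)\in\Pi\times\Pi^\perp$, dilated by $1/\lambda_n$, and multiply the densities by $\lambda_n^2$. Let $\lambda_n\to0$ so slowly that $\varepsilon_n/\lambda_n\to0$ and that the rescaled $e_n$ and $T_n$ converge to $\theta\mathcal H^2|_\Pi$ and $P\theta\mathcal H^2|_\Pi$. Then the tangential energy
$$\tau_n=e_n-\tfrac12\operatorname{tr}_\Pi T_n=\sum_{l=1,2}|\nabla_{y_l}\psi_n|^2+\varepsilon_n^2|\iota_{y_l}F_n|^2$$
tends to zero in $L^1_{loc}$ after rescaling.

Let $E_n(y)=\int\chi(|z|)e_n(y,z)\,dz$. Apply (3.4) to $\chi(|z|)Y(y)$ with $Y$ tangent to $\Pi$. This gives
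$$\Big|\int E_n\operatorname{div}Y\Big|\le o(1)\|Y\|_{C^1}.$$
By Allard's constancy lemma [A], nonnegative functions which are bounded in $L^1$ and satisfy this inequality subconverge in $L^1_{loc}$ to a constant. So $E_n\to\theta$ in $L^1_{loc}$.

In the original scale, Theorem 3.1(2),(3) and a covering argument give
$$\operatorname{vol}(B_{4\lambda_n}\cap\{\varrho<\rho\})\le C\lambda_n^2\rho^2\qquad(\rho\ge\varepsilon_n).$$
Fix a large $L$. By Theorem 3.1(4), the rescaled energy of the region $\{\varrho\ge L\varepsilon_n\}$ is at most $Ce^{-cL}+o(1)$.

By Chebyshev's inequality and the weak $L^1$ bound for the maximal function, we can choose points $y_n$ in the unit disc of $\Pi$ such that:

- $E_n(y_n)\to\theta$;
- the region $\{\varrho\ge L\varepsilon_n\}$ contributes at most $Ce^{-cL}$ to $E_n(y_n)$;
- the maximal function of $\int\chi\tau_n\,dz$, over radii at most $1$, tends to zero at $y_n$.

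Take points of these slices with $\varrho<L\varepsilon_n$. By Theorem 3.1(3) their $z$-coordinates tend to zero. Blow up at scale $\varepsilon_n$ about them. A subsequence converges smoothly to a bounded solution of (1.2) on $\mathbb R^4$, with $\varepsilon=1$ and constant $\omega$.

This limit has nonzero energy density somewhere. By the third property it is gauge equivalent to a solution independent of $y$, with planar energy at most $\theta$. Its component $\beta$ satisfies $\nabla^*\nabla\beta=(w-f)\beta$ with $w-f\le-f/2$, so $\beta=0$.

Thus $\alpha$ is a finite energy critical point of the planar abelian Higgs functional. By Taubes' theorem [T2], every such critical point is a vortex or an antivortex. Its energy is therefore $2\pi f(y_0)N$, where $N\ge1$ is the absolute value of its degree.

So at most $\theta/(2\pi f(y_0))$ such sequences of centres can have mutual distances $\gg\varepsilon_n$. Passing to subsequences, choose a maximal family of them. Every point of the slice with $\varrho<L\varepsilon_n$ then lies within $O(\varepsilon_n)$ of a centre. The first two properties give
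$$\Big|\theta-2\pi f(y_0)\sum_iN_i\Big|\le Ce^{-cL}.$$
Let $L\to\infty$. This proves integrality.

For large $L$ there is at least one centre. Its vortex has nonzero degree, so $\alpha_n$ has zeros tending to $y_0$. This argument applies to every subsequence, and the points $y_0$ are dense in $S$. Conversely, the zeros of $\alpha_n$ in $K$ lie in $S_{\varepsilon_n}$. This proves (a)(3).

Step 4. The current.

We use [PPS, Theorem 1.2(i)]. It states that on a closed oriented manifold, for smooth pairs with $|u|\le1$ and bounded $AH_\varepsilon$, the Jacobians subconverge as $\varepsilon\to0$ to $2\pi$ times an integral cycle dual to the first Chern class.

By (2.2), the sections $\hat u_n$ have bounded energy on $X\setminus N_\delta$. Extend them by reflection to the double of this manifold and mollify. Apply the theorem there, and let $\delta\to0$ along a diagonal sequence. We get $\mathcal J_n\to2\pi\Gamma$ in $X'$, where $\Gamma$ is a locally integral cycle in the class $c_1(E)$.

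By (2.1) and (2.2), $2\pi\|\Gamma\|$ is bounded by $\mu$ plus an absolutely continuous measure. Since $\|\Gamma\|$ is singular, $\|\Gamma\|\le\|V\|$. In particular $\Gamma\in\mathcal Z$.

The forms $\langle\nabla\hat u_n,i\hat u_n\rangle$ are locally bounded in $L^2$ and tend to zero off $S$. So they tend to zero in $L^1_{loc}$, and (2.1) gives (a)(2).

Step 5. The energy.

Step 1 and Theorem 4.1 give (a)(1). Since $|\psi_n|^2\to f$ in $L^2$, we have
$$\mathcal E_{\varepsilon_n}(A_n,\psi_n)\to b+2\pi\mathbf M(V).$$
Now (a)(4) follows from (1.1) and Lemma 1.5.

Step 6. Minimizers and minimax solutions.

Minimizers have bounded energy by Lemma 2.2, so (a) applies. By (a)(4) and Lemma 2.2,
$$\mathbf M(\Gamma)\le\mathbf M(V)\le\mathbf M(\Gamma')\qquad\text{for all }\Gamma'\in\mathcal Z .$$
Hence $\|V\|=\|\Gamma\|$ and $\Gamma$ has least area. As this holds for a subsequence of every sequence $\varepsilon_n\to0$, the formula for the limit follows. Its vanishing is the equality case of Wirtinger's inequality.

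A two-dimensional area minimizing integral current in a smooth Riemannian manifold is, near each interior point, a finite sum of branched minimal discs ([C], [DSS]). This completes (b).

The solutions in (c) exist by Lemma 2.1. By Lemma 2.3 their energy is bounded for fixed $k$, and exceeds $\ell_0(\varepsilon)$ for large $k$. They are irreducible, because $\psi\equiv0$ forces $\int e\ge c\varepsilon^{-2}$. The bounds for $\mathbf M(V_k)$ follow from (a)(4) and Lemma 2.3. Widely separated values of $k$ give different levels, which proves the last assertion. ∎

*Remark 5.1.* We used $d\omega=0$ only in (1.1) and Lemma 1.5. So for the functional $\mathcal E_\varepsilon$, the convergence and existence statements hold for every transverse self-dual form, with (a)(4) replaced by $\mathcal E_{\varepsilon_n}\to b+2\pi\mathbf M(V)$. In this form they apply to every closed oriented Riemannian 4-manifold.
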